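# Almost no numerical semigroup is Weierstrass

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaplan and Ye proved that the proportion of numerical semigroups of genus $g$ that fail Buchweitz's criterion tends to zero. They left open the density of the Weierstrass semigroups. We prove that this density is zero: only $O(1.604^g)$ semigroups of genus $g$ are Weierstrass, while the total number grows like $(1.618\ldots)^g$. The proof rests on a new necessary condition for a semigroup to be Weierstrass. We also put the Kaplan–Ye theorem in sharp form: the number of semigroups failing Buchweitz's criterion has exact order $g^{-1/2}(27/4)^{g/4}$.

## 1. Introduction

A *numerical semigroup* is a submonoid $S$ of $\mathbb N=\{0,1,\dots\}$ whose set of *gaps* $H=\mathbb N\setminus S$ is finite. Its genus is $g=|H|$, its Frobenius number is $F=\max H\le 2g-1$, and its multiplicity $m$ is its least positive element. Zhai [Za] proved that the number $N(g)$ of semigroups of genus $g$ is asymptotic to a positive constant times $\varphi^g$, where $\varphi=(1+\sqrt5)/2$.

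The semigroup $S$ is *Weierstrass* over an algebraically closed field $K$ if, for some point $P$ on a smooth projective curve over $K$, it is the set of pole orders at $P$ of the functions regular away from $P$. The curve then has genus $g$. Hurwitz asked which semigroups are Weierstrass. Buchweitz [B] showed that the $n$-fold sumsets of the gaps of a Weierstrass semigroup with $g\ge2$ satisfy
$$|nH|\le(2n-1)(g-1)\qquad(n\ge2).\tag{1}$$

Among the semigroups of genus $g$, let $NB(g)$ count those that violate (1) for some $n$, and let $NB_2(g)$ count those that violate it for $n=2$. Let $NW(g)$ count those that are Weierstrass over at least one algebraically closed field.

### Previous results

The main theorem of Kaplan and Ye [KY], answering a question of Komeda [Ko], is that $NB(g)/N(g)\to0$. Zhu [Zu, Theorem 1.7] later strengthened its key ingredient, showing that semigroups with $F>(2+\varepsilon)m$ are exponentially rare.

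Eisenbud and Harris [EH] and Pflueger [P] gave sufficient conditions for being Weierstrass. Kaplan and Ye showed that the Eisenbud–Harris family has density zero. Obstructions other than (1) come from coverings (Stöhr and Torres [To]) and, most recently, from free resolutions (Eisenbud and Schreyer [ES]). See [St] for the related theory of non-smoothable curves.

Kaplan and Ye asked whether a positive proportion of semigroups are Weierstrass, and whether a positive proportion are not. To my knowledge both questions have remained open, and the growth rate of $NB(g)$ was unknown.

### New results

**Theorem A.** *We have $NW(g)=O(1.604^g)$. In particular $NW(g)/N(g)=O(0.992^g)$.*

**Theorem B.** *For large $g$, both $NB(g)$ and $NB_2(g)$ lie between two positive constant multiples of $g^{-1/2}(27/4)^{g/4}$.*

Here $(27/4)^{1/4}=1.6118\ldots$. The two theorems together strengthen the main theorem of [KY] as follows.

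**Corollary.** *All but a proportion $O(0.997^g)$ of the semigroups of genus $g$ satisfy every inequality (1) and yet are not Weierstrass in any characteristic. Moreover, $NW(g)/NB(g)\to0$ exponentially fast.*

We do not claim that the constant $1.604$ is optimal.

We now state the obstruction behind Theorem A. Fix a field $K$ and integers $1\le p<u$. The letter $I$ always denotes a $p$-subset $\{i_1<\dots<i_p\}$ of $\{1,\dots,u\}$, and $e_I$ is the corresponding basis vector of $\bigwedge^pK^u$. The simplicial boundary map is
$$\partial e_I=\sum_{j=1}^p(-1)^{j-1}e_{I\setminus\{i_j\}}.$$
For a family $\mathcal K$ of $p$-subsets, let $\operatorname{rk}\mathcal K$ be the dimension of the span of $\{\partial e_I:I\in\mathcal K\}$. The family of all $B=\binom up$ subsets has rank $r=\binom{u-1}{p-1}$.

For $c\in\mathbb N^u$ write $c_I=\sum_{i\in I}c_i$. For a cofinite set $X\subseteq\mathbb N$, define
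$$\mathcal K_s(X)=\{I:s-c_I\in X\},\qquad D_c(X)=\sum_{s\ge0}\Big(1-\frac{\operatorname{rk}\mathcal K_s(X)}r\Big).$$
Only finitely many terms of this sum are nonzero.

**Theorem C.** *Let $S$ be a Weierstrass semigroup over $K$ of genus $g$. Let $b$ be an integer such that $b-c_1,\dots,b-c_u$ are gaps of $S$. Then*
$$D_c(S)\ \ge\ g-\frac{u-p}{u-1}\,(2g-1-b).$$

Here is the idea of the application. A typical semigroup has $g\approx1.382m$ and $F\approx2m$, and on $[m,2m]$ it resembles a random set of density $0.618$. Take $b\approx 2m$ and $p/u=4/7<0.618$, with $u$ large. Then $\mathcal K_s(S)$ has nearly full rank for most $s>m$, so $D_c(S)\approx m$. But Theorem C requires $D_c(S)$ to be at least about $(g+6m)/7\approx1.05m$.

Throughout, intervals of indices or of semigroup elements are intervals of integers.

## 2. Proof of Theorem C

We use exterior powers of a kernel bundle, a standard tool in the study of syzygies [L].

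Let $(C,P)$ realize $S$, and let $t$ be a local parameter at $P$. Put
$$a_i=b-c_i,\qquad a_I=\sum_{i\in I}a_i=pb-c_I,\qquad a=\sum_{i=1}^ua_i,\qquad\kappa=\frac{u-p}{u-1}.$$
Since $a_i$ is a gap, Riemann–Roch gives a regular differential with expansion $\omega_i=t^{a_i}(1+O(t))\,dt/t$ at $P$.

For $n\in\mathbb Z$, let $V_n$ be the space of tuples $(f_I)$, with $f_I\in H^0(C,\mathcal O((n+a_I)P))$, such that
$$\sum_I\sum_{j=1}^p(-1)^{j-1}f_I\,\omega_{i_j}\,e_{I\setminus\{i_j\}}=0.\tag{2}$$
We bound $\dim V_n$ from both sides.

*Lower bound.* The $\omega_i$ define a nonzero map $\bigoplus_i\mathcal O(a_iP)\to\Omega_C(P)$. Its image is a line bundle of degree at most $2g-1$. So its kernel $M$ is a vector bundle of rank $u-1$ and degree at least $a-2g+1$.

The bundle $\bigwedge^pM$ has rank $B-r$ and degree $\binom{u-2}{p-1}\deg M=\kappa r\deg M$. Contraction with $(\omega_1,\dots,\omega_u)$ kills $\bigwedge^pM$, so every section of $(\bigwedge^pM)(nP)$ lies in $V_n$. By Riemann–Roch,
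$$\dim V_n\ge(B-r)(n+1-g)+\kappa r(a-2g+1).\tag{3}$$

*Upper bound.* Put $s=n+pb$, so that $n+a_I=s-c_I$. For $(f_I)\in V_n$, write $f_I=t^{-n-a_I}(\gamma_I+O(t))$. If $\gamma_I\ne0$, then $s-c_I\in S$, that is, $I\in\mathcal K_s(S)$.

For each $(p-1)$-set $J$, take the coefficient of $t^{-n-a_J}dt/t$ in the $e_J$-component of (2). This gives $\partial(\sum\gamma_Ie_I)=0$. The kernel of the map $(f_I)\mapsto(\gamma_I)$ is $V_{n-1}$. Hence
$$\dim V_n-\dim V_{n-1}\le|\mathcal K_s(S)|-\operatorname{rk}\mathcal K_s(S).$$

We have $V_n=0$ for $n<-pb$. For large $n$, each $I$ lies in $\mathcal K_s(S)$ for exactly $n+a_I+1-g$ values $s\in[0,n+pb]$. Also $\sum_Ia_I=ra$. Summing the last inequality therefore gives, for large $n$,
$$\dim V_n\le B(n+1-g)+ra-r\big(n+pb+1-D_c(S)\big).\tag{4}$$

Comparing (3) with (4) and dividing by $r$, we get
$$D_c(S)\ge g+pb-(1-\kappa)a-\kappa(2g-1).$$
The theorem follows, because $a\le ub$ and $(1-\kappa)u=p-\kappa\ge0$. ∎

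## 3. The invariant $D_c$ of a random set

In Sections 3 and 5 we take $u=7\nu$ and $p=4\nu$ for a positive integer $\nu$, and put
$$\theta=p/u=r/B=4/7.$$
A *$t$-random* subset of a set contains each element independently with probability $t$.

We use two standard facts. Consider a nontrivial increasing event for a $t$-random subset of a finite set, where $0<t<1$. Let $h(t)$ be its probability, and let $\iota_j(t)$ be the probability that the element $j$ is pivotal. The Margulis–Russo formula says that $h'=\sum_j\iota_j$. Talagrand's inequality [Ta, Corollary 1.2] gives an absolute constant $\alpha>0$ such that
$$h'\ge\alpha\,h(1-h)\log\frac1{\max_j\iota_j}.\tag{5}$$

The proof of the next lemma follows the method used in [KKM+] to show that Reed–Muller codes achieve capacity.

**Lemma 1.** *Let $\varepsilon>0$ and let $\nu$ be sufficiently large in terms of $\varepsilon$. Over every field, a $\theta$-random family of $p$-subsets has expected rank at least $(1-\varepsilon)r$.*

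*Proof.* Let $R(t)$ be the expected rank of a $t$-random family. Fix $I$. Let $h(t)$ be the probability that $\partial e_I$ lies in the span of the $\partial e_J$, where $J$ runs over a $t$-random family of $p$-subsets different from $I$. This event is increasing and nontrivial.

Permutations of $\{1,\dots,u\}$ commute with $\partial$ and permute the $e_I$ up to sign. So $h$ does not depend on $I$, and $R'=B(1-h)$. Since $R(0)=0$ and $R(1)=r$, we have $\int_0^1(1-h)=\theta$. Consequently
$$\frac{r-R(\theta)}B=\int_\theta^1(1-h)=\int_0^\theta h\le2\int_0^1h(1-h).\tag{6}$$
The inequality holds because $h$ is increasing, so either $h\le\frac12$ on $[0,\theta]$ or $h\ge\frac12$ on $[\theta,1]$.

The event is invariant under the stabilizer of $I$. For $J\ne I$, put $j=|I\setminus J|$, so that $1\le j\le u-p<p$. The orbit of $J$ has size $\binom pj\binom{u-p}j\ge p$. Hence $\max_J\iota_J\le h'/p$.

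At points where $h'\le\sqrt p$, inequality (5) gives $h(1-h)\le2h'/(\alpha\log p)$. At all other points, $h(1-h)\le h'/\sqrt p$. As $\int_0^1h'=1$, the right side of (6) is at most $4/(\alpha\log p)+2/\sqrt p$. This tends to zero, uniformly in the field. ∎

The next lemma is a weighted form of the usual bounded-differences argument.

**Lemma 2.** *Let $U$ be a finite set and let $\beta,y>0$. Suppose that $\Phi:2^U\to\mathbb R$ satisfies $0\le\Phi(X)-\Phi(X\cup\{j\})\le\ell$ for all $X$ and $j$. Let $\mathbb E\Phi$ be its mean on a $\theta$-random subset. Then*
$$\sum_{X\subseteq U}\beta^{|U\setminus X|}y^{\Phi(X)}\le y^{\mathbb E\Phi}Z^{|U|},\qquad Z=\max\{1+\beta,\ y^{-(1-\theta)\ell}+\beta y^{\theta\ell}\}.$$

*Proof.* We use induction on $|U|$; the case $U=\emptyset$ is trivial. Fix $j\in U$. For $X\subseteq U\setminus\{j\}$ put
$$\Psi(X)=\theta\,\Phi(X\cup\{j\})+(1-\theta)\Phi(X),\qquad d=\Phi(X)-\Phi(X\cup\{j\}).$$
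Then
$$y^{\Phi(X\cup\{j\})}+\beta y^{\Phi(X)}=y^{\Psi(X)}\big(y^{-(1-\theta)d}+\beta y^{\theta d}\big)\le Zy^{\Psi(X)},$$
because the bracket is convex in $d$ and $0\le d\le\ell$. The function $\Psi$ satisfies the hypothesis on $U\setminus\{j\}$ and has the same mean as $\Phi$, so induction applies. ∎

For the proof of Theorem A we fix
$$x=0.6235,\qquad y=1.033.$$
Direct calculation gives $1/x<1.604$, $xy^3<1$, and
$$x+x^2/y<0.6235+0.3764<1,\qquad xy^{-21/4}+x^2y^6<0.526+0.473<1.\tag{7}$$

**Lemma 3.** *Let $\varepsilon$ and $\nu$ be as in Lemma 1, and let $b,\Delta$ be positive integers. Suppose that $0\le c_i<\Delta$ for all $i$, and that the sums $c_I$ are distinct. Let $G,U$ be disjoint subsets of $[0,b]$. Summing over all sets $T=\mathbb N\setminus(G\cup Y)$ with $Y\subseteq U$, we have*
$$\sum_T(x/y)^{|\mathbb N\setminus T|}\,y^{7D_c(T)}\le y^{7\varepsilon b+14p\Delta}\,(xy^6)^{|G|}\,x^{-|U|}.$$

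*Proof.* Adding an element $j$ to a cofinite set $X$ adds each $I$ to just one of the families $\mathcal K_s(X)$, namely the one with $s=j+c_I$. Therefore
$$0\le D_c(X)-D_c(X\cup\{j\})\le B/r=7/4.\tag{8}$$

Let $X$ be the union of $(b,\infty)$ and a $\theta$-random subset of $[0,b]$. For $p\Delta\le s\le b$, the numbers $s-c_I$ are distinct elements of $[0,b]$, so $\mathcal K_s(X)$ is $\theta$-random. For $s\ge b+p\Delta$, the family $\mathcal K_s(X)$ contains every $I$. At most $2p\Delta$ values of $s$ remain. Lemma 1 thus gives
$$\mathbb ED_c(X)\le\varepsilon b+2p\Delta.$$

Let $T=\mathbb N\setminus(G\cup(U\setminus X))$. Then $X\subseteq T\cup(X\cap G)$, so (8) gives $D_c(T)\le D_c(X)+\frac74|X\cap G|$. Taking expectations,
$$\mathbb ED_c(T)\le\varepsilon b+2p\Delta+|G|.$$

Now apply Lemma 2 to $7D_c(T)$, viewed as a function of $T\cap U$, with $\beta=x/y$ and $\ell=49/4$. By (7),
$$Z=\max\{1+x/y,\ y^{-21/4}+xy^6\}\le1/x.$$
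Multiplying the resulting bound by $(x/y)^{|G|}$ proves the lemma. ∎

## 4. Kunz words

We quote two results from Zhu [Zu]. The first follows from [Zu, Theorem 1.5], which bounds the exponential growth rate in question by a constant approximately equal to $1.5493$.

**(Z1)** *The number of semigroups of genus $g$ with $F>3m$ is $O(1.55^g)$.*

Note that $F$ is never a multiple of $m$. A semigroup with $F<3m$ is determined by its *Kunz word* $w_1\cdots w_{m-1}$, where $w_i\in\{1,2,3\}$ is the number of gaps congruent to $i$ modulo $m$.

Call a word in $\{1,2,3\}$ *admissible* if there are no $i,j$, possibly equal, with $w_i=w_j=1$ and $w_{i+j}=3$. These Kunz words and their prefixes are admissible, because $m+i,\,m+j\in S$ implies $2m+i+j\in S$.

Given $v_1,v_2,v_3>0$, give a word the weight $\prod_iv_{w_i}$, and put
$$Q=(v_2+v_3)(v_1+v_2+v_3).$$
The second result is [Zu, Corollary 2.2] for the alphabet $\{1,2,3\}$ and threshold $3$. It is derived there from a theorem of Zhao [Zo].

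**(Z2)** *Let $A\subseteq\mathbb Z/k\mathbb Z$ have size $L\ge1$. Consider the words indexed by $\mathbb Z/k\mathbb Z$ that have no $i,j$ with $i+j\in A$ and $w_i=w_j=1$. Their total weight is at most $\Sigma^{k/(2L)}$. Here $\Sigma$ is the total weight of the ordered pairs of words of length $L$ in which at least one word avoids the letter $1$.*

Clearly $\Sigma\le2Q^L$. The following use of a cluster of threes is adapted from [Zu, Section 5].

**Lemma 4.** *Let $L\le\Delta\le k$. The admissible words of length $k$ with at least $L$ threes among their last $\Delta$ letters have total weight at most $C_1^\Delta(2^{1/L}Q)^{k/2}$, where $C_1=2(v_1+v_2+v_3)/v_3$.*

*Proof.* Choose a set $A\subseteq(k-\Delta,k]$ of $L$ positions of threes. There are at most $2^\Delta$ choices. Replace the last $\Delta$ letters by threes. The words that give a particular new word have total weight at most $(C_1/2)^\Delta$ times its weight.

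The new word satisfies the condition in (Z2). Indeed, let $i,j\in[1,k]$ carry the letter $1$ in the new word. Then $i+j\notin A$, by admissibility of the original word. Also $i+j-k\le i\le k-\Delta$, so $i+j-k\notin A$. The lemma now follows from (Z2). ∎

## 5. Proof of Theorem A

Fix $\varepsilon>0$ with $y^{29\varepsilon}/x<1.604$. Fix $\nu$ so large that Lemma 1 holds and $\frac{u-p}{u-1}\le\frac37+\varepsilon$. Put $L=3^u$ and $\Delta=\lceil\sqrt g\,\rceil$, and let $g$ be large. Let $S$ be a semigroup of genus $g$ that is Weierstrass over some field $K$.

**Step 1: removing sparse large gaps.** Call a gap $n$ *crowded* if $(n-\Delta,n]$ contains at least $L$ gaps. Cover $[1,2g]$ by $2\Delta$ intervals of length $\Delta$. Each contains fewer than $L$ uncrowded gaps, so at most $2L\Delta$ gaps are uncrowded. In particular, crowded gaps exist.

Let $b$ be the largest crowded gap, and put $T=S\cup(b,\infty)$. Then $T$ is a semigroup with Frobenius number $b$ and genus $g(T)\le g$. The gap $b$ is still crowded in $T$, and $|T\setminus S|\le2L\Delta$. Each $T$ arises from at most $(2g+1)^{2L\Delta}=e^{o(g)}$ semigroups $S$, so it suffices to count the possible $T$.

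Let $m$ now denote the multiplicity of $T$. By (Z1), only $O(1.55^g)$ of the possible $T$ have $b>3m$. From now on assume $b<3m$.

**Step 2: applying the obstruction.** Choose gaps $a_1,\dots,a_u\in(b-\Delta,b]$ with distinct subset sums. This can be done greedily. After $j<u$ choices we need only avoid the numbers $\sum_{i\le j}\eta_ia_i$ with $\eta_i\in\{0,\pm1\}$, and there are at most $3^j<L$ of these.

Put $c_i=b-a_i$. Then $0\le c_i<\Delta$, and the $c_I$ are distinct. Since $0\le2g-1-b\le2g$, Theorem C gives
$$7D_c(S)\ge g+3b-14\varepsilon g.$$
By (8), $D_c(T)\ge D_c(S)-O(\sqrt g)$. So for large $g$,
$$E(T):=7D_c(T)-g(T)-3b\ \ge\ -15\varepsilon g.\tag{9}$$

There are only polynomially many choices of $(m,b,c)$. The field enters only through the function $\operatorname{rk}$, and the number of possible such functions is bounded in terms of $u$. Fix all of these data.

Let $\mathcal T$ be the set of semigroups with multiplicity $m$ and Frobenius number $b$ in which $b$ is crowded.

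**Step 3: a weighted count.** We claim that, uniformly in the fixed data,
$$\sum_{T\in\mathcal T}x^{g(T)}y^{E(T)}\le y^{14\varepsilon g}e^{o(g)}.\tag{10}$$
Each summand equals $y^{-3b}(x/y)^{g(T)}y^{7D_c(T)}$. Put $\Lambda=y^{14\varepsilon g+14p\Delta}$. Since $b<2g$, this bounds the first factor on the right in Lemma 3.

*Case $b<2m$.* Apply Lemma 3 with $G=[1,m-1]$ and $U=[m,b]$. Here $b=|G|+|U|$ and $|U|\le|G|+1$. So the sum in (10) is at most
$$\Lambda\,y^{-3b}(xy^6)^{|G|}x^{-|U|}=\Lambda\,(xy^3)^{|G|-|U|}\le\Lambda/(xy^3).$$

*Case $b=2m+k$ with $1\le k<m$.* Fix the prefix $w_1\cdots w_k$ of the Kunz word of $T$, and let $\sigma$ be the sum of its letters. All later letters are $1$ or $2$. So the prefix determines the set $G$ of gaps outside $U=(m+k,2m)$, and
$$|G|=\sigma+|U|,\qquad b=2|U|+3k+2.$$
By Lemma 3, this prefix contributes at most
$$\Lambda\,y^{-3b}(xy^6)^{|G|}x^{-|U|}=\Lambda\,y^{-6}(xy^6)^\sigma y^{-9k}=\Lambda\,y^{-6}\prod_{i=1}^kv_{w_i},$$
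where
$$v_1=xy^{-3}<0.566,\qquad v_2=x^2y^3<0.429,\qquad v_3=x^3y^9<0.325.$$
For these weights $Q<0.754\cdot1.32<0.996$. Since $L\ge3^7$, we have $2^{1/L}Q<1$.

If $k<\Delta$, the total weight of all prefixes is at most $1.32^\Delta$. If $k\ge\Delta$, the prefix has at least $L$ threes among its last $\Delta$ letters, because $b$ is crowded. By Lemma 4, the total weight is then at most $C_1^\Delta$. Both bounds are $e^{o(g)}$, which proves (10).

**Step 4: conclusion.** Each $T\in\mathcal T$ that has genus at most $g$ and satisfies (9) contributes at least $x^gy^{-15\varepsilon g}$ to (10). So there are at most $(y^{29\varepsilon}/x)^ge^{o(g)}$ such $T$. Summing over the data of Step 2 and using Step 1,
$$NW(g)\le e^{o(g)}\big(1.55^g+(y^{29\varepsilon}/x)^g\big)=O(1.604^g).$$
The bound on the proportion follows from Zhai's theorem, since $1.604/\varphi<0.992$. ∎

## 6. Proof of Theorem B

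Since $NB_2(g)\le NB(g)$, it suffices to bound $NB(g)$ from above and $NB_2(g)$ from below.

**Lemma 5.** *With weights $(v_1,v_2,v_3)=(4,2,1)$, the total weight $P_k$ of the admissible words of length $k$ ending in $3$ is $O(725^{k/4})$.*

*Proof.* Fix $L$ with $2^{1/L}\cdot720<725$. Let $k$ be large and put $\Delta=\lceil\sqrt k\,\rceil$.

Given a word, let $d$ be the largest integer in $[\Delta,k]$ such that at least $L$ positions in $(d-\Delta,d]$ carry a three. Put $d=0$ if there is no such integer. Let $A$ be the set of positions of threes after $d$.

We can cover $(d,k]$ by at most $\Delta$ intervals $(d'-\Delta,d']$ with $d'>d$ and $\Delta\le d'\le k$. Hence $|A|\le L\Delta$, and there are $e^{o(k)}$ choices of $(d,A)$. Fix one, and let $W$ be the total weight of the corresponding words. We bound $W$ in two ways.

First, apply Lemma 4 to the first $d$ letters, with $Q=21$. Each later position contributes at most $v_1+v_2=6$. Thus
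$$W\le C_1^\Delta\,2^{k/(2L)}\,21^{d/2}\,6^{k-d},$$
and this also holds when $d=0$.

Second, pair position $i$ with $k-i$, for $1\le i<k/2$. Since $w_k=3$, no pair consists of two ones. A pair disjoint from $A$ therefore has total weight at most $20$, $26$ or $33$, according as $0$, $1$ or $2$ of its positions are at most $d$. A pair meeting $A$ has weight at most $7$. The unpaired positions together contribute at most $7$. Since $26=20\cdot1.3$ and $33<20\cdot1.3^2$,
$$W\le7\cdot20^{k/2}\,1.3^d.$$

Multiply the two bounds and use $1.3\sqrt{21}<6$. This gives
$$W^2\le7C_1^\Delta\,(2^{1/L}\cdot720)^{k/2}.$$
Taking square roots and summing over $(d,A)$ proves the lemma. ∎

### The upper bound

We have $nH\subseteq[n,nF]$. So a violation of (1) forces $n(F-1)\ge(2n-1)(g-1)$, and hence
$$2F-3g\ge-1.\tag{11}$$
By (Z1), it suffices to count the semigroups with $F<3m$ that satisfy (11).

Split the Kunz word after its last three. This gives a prefix, possibly empty, of length $k$ and letter sum $\sigma$, followed by a suffix with $i$ ones and $j$ twos. Then
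$$g=\sigma+i+2j,\qquad m=k+i+j+1,\qquad F\le2m+k.$$
So (11) implies
$$\tau:=i-2j\ge3\sigma-6k-5.\tag{12}$$

Put $\xi=(4/27)^{1/4}$ and $\zeta=(4/3)^{1/4}>1$. Then
$$\xi\zeta=\tfrac23,\qquad\xi^2\zeta^{-2}=\tfrac13,\qquad\xi\zeta^{-3}=\tfrac12,\qquad\zeta^6=8/\sqrt{27}.$$
For a fixed prefix, $\tau$ determines $i$ and $j$. By the standard bound on binomial probabilities, the number of suffixes with a given $\tau$ is
$$\binom{i+j}j=\xi^{\sigma-g}\zeta^{-\tau}\binom{i+j}j\Big(\frac23\Big)^i\Big(\frac13\Big)^j=O\Big(\frac{\xi^{\sigma-g}\zeta^{-\tau}}{\sqrt{g-\sigma+1}}\Big).$$

Sum this geometric series over the $\tau$ satisfying (12). Using $(g-\sigma+1)(\sigma+1)\ge g$ and $\sigma\le3k$, we find that the prefix contributes
$$O\big(g^{-1/2}\xi^{-g}\cdot\sqrt{3k+1}\;\xi^\sigma\zeta^{6k-3\sigma}\big).$$
Now $\xi^\sigma\zeta^{6k-3\sigma}=27^{-k/2}\,2^{3k-\sigma}$, and $2^{3k-\sigma}$ is the weight of the prefix in Lemma 5. With $P_0=1$, the total over all prefixes is
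$$O\Big(g^{-1/2}\xi^{-g}\sum_{k\ge0}\sqrt{3k+1}\;729^{-k/4}P_k\Big).$$
The series converges by Lemma 5. Hence $NB(g)=O\big(g^{-1/2}(27/4)^{g/4}\big)$.

### The lower bound

Fix an integer $q\ge4\sum_{s\ge0}(15/16)^{s/2-1}$. Put $m=\lceil3g/4\rceil+q$ and $j=g-m+1$, and let $g$ be large.

For each $j$-subset $Y\subseteq[1,m-1]$, the set $H=[1,m-1]\cup(m+Y)$ is the gap set of a semigroup of genus $g$. Since $m=3g/4+O(1)$ and $j=g/4+O(1)$, Stirling's formula shows that the number $\binom{m-1}j$ of these semigroups has order $g^{-1/2}(27/4)^{g/4}$. We show that at least half of them violate (1) for $n=2$.

Let $Y$ be a uniformly random $j$-subset of $[1,m-1]$, and let $Y'$ be a $\frac14$-random subset. Since $j/(m-1)\to\frac13$, we have $\Pr(|Y'|\le j)\ge\frac12$ for large $g$. So a decreasing event is at most twice as likely for $Y$ as for $Y'$.

For $s\in[0,2m]$, there are at least $\min(s,2m-s)/2-1$ disjoint two-element subsets of $[1,m-1]$ with sum $s$. Hence
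$$\Pr(s\notin Y+Y)\le2\,(15/16)^{\min(s,\,2m-s)/2-1}.$$
The expected size of $[0,2m]\setminus(Y+Y)$ is therefore at most $q$. By Markov's inequality, at least half of all $Y$ satisfy $|Y+Y|\ge2m+1-2q$.

Finally, $H$ contains both $Y$ and $m+Y$. So $2H$ contains the disjoint sets $Y+Y$ and $2m+Y+Y$. For the $Y$ just found,
$$|2H|\ge4m+2-4q>3(g-1).$$
This gives the lower bound for $NB_2(g)$ and completes the proof of Theorem B. ∎

The Corollary follows from Theorems A and B and Zhai's theorem, because $1.604<(27/4)^{1/4}<0.997\,\varphi$.

## References

- [B] R.-O. Buchweitz, *On Zariski's criterion for equisingularity and non-smoothable monomial curves*, preprint, 1980.
- [EH] D. Eisenbud and J. Harris, *Existence, decomposition, and limits of certain Weierstrass points*, Invent. Math. 87 (1987).
- [ES] D. Eisenbud and F.-O. Schreyer, *Minimal non-Weierstrass semigroups*, arXiv:2603.00780.
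- [KY] N. Kaplan and L. Ye, *The proportion of Weierstrass semigroups*, J. Algebra 373 (2013); arXiv:1202.6331.
- [Ko] J. Komeda, *Non-Weierstrass numerical semigroups*, Semigroup Forum 57 (1998).
- [KKM+] S. Kudekar, S. Kumar, M. Mondelli, H. Pfister, E. Şaşoğlu and R. Urbanke, *Reed–Muller codes achieve capacity on erasure channels*, IEEE Trans. Inform. Theory 63 (2017).
- [L] R. Lazarsfeld, *A sampling of vector bundle techniques in the study of linear series*, in Lectures on Riemann Surfaces, World Scientific, 1989.
- [P] N. Pflueger, *On nonprimitive Weierstrass points*, Algebra Number Theory 12 (2018).
- [St] J. Stevens, *Non-smoothable curve singularities*, arXiv:2504.00854.
- [Ta] M. Talagrand, *On Russo's approximate zero-one law*, Ann. Probab. 22 (1994).
- [To] F. Torres, *Weierstrass points and double coverings of curves*, Manuscripta Math. 83 (1994).
- [Za] A. Zhai, *Fibonacci-like growth of numerical semigroups of a given genus*, Semigroup Forum 86 (2013).
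- [Zo] Y. Zhao, *The bipartite swapping trick on graph homomorphisms*, SIAM J. Discrete Math. 25 (2011).
- [Zu] D. G. Zhu, *Sub-Fibonacci behavior in numerical semigroup enumeration*, Comb. Theory 3 (2023); arXiv:2202.05755.
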